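\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\qedef}{\hfill$\diamondsuit$}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\n}{\mathbf n}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Lattice points in an arbitrary ellipse]{Lattice points in an arbitrary ellipse: a power of the logarithm in both directions}
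\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P(t)$ be the error in approximating by its area the number of lattice points in an ellipse that has been dilated by the factor $t$. When the centre is a lattice point, a method of Hardy's produces negative values of $P(t)$ of size $t^{1/2}(\log t)^{1/4}$. That method yields no positive values, and it does not apply to a general centre. In this paper we prove that $P(t)=\Omega_\pm\big(t^{1/2}(\log t)^c\big)$, with an absolute constant $c>0$, for every ellipse and every centre. No arithmetic or Diophantine hypothesis is imposed, and there is no exceptional set. The main step is to show that, at infinitely many scales, many of the square roots of the values of any positive definite real binary quadratic form are independent to singly exponential precision.
\end{abstract}

\tableofcontents

\section{Introduction}

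Let $\E$ be the closed region bounded by an ellipse centred at the origin, let $|\E|$ be its area, and let $\alpha\in\R^2$. We study the error term
\[
P(t)=\#\big(\Z^2\cap(\alpha+t\E)\big)-|\E|t^2 .
\]
When $\E$ is the unit disk and $\alpha=0$, this is the error term in the Gauss circle problem. Hardy~\cite{Hardy} showed that it is $\Omega_-\big(t^{1/2}(\log t)^{1/4}\big)$ and claimed the same for positive values, a claim that he did not substantiate (see~\cite[Section 1.2]{IKKN}). His theorem has been sharpened by powers of $\log\log t$, most recently by Lamzouri~\cite{Lamzouri}. For positive values, work of Ingham~\cite{Ingham} and Gangadharan~\cite{Gang} led to the estimate
\begin{equation}\label{CK bound}
P(t)=\Omega_+\Big(t^{1/2}\exp\big(c(\log\log t)^{1/4}(\log\log\log t)^{-3/4}\big)\Big)
\end{equation}
of Corr\'adi and K\'atai~\cite{CK}, which is quoted in~\cite{Lamzouri} as the strongest available. The factor gained in~\eqref{CK bound} is smaller than every power of $\log t$.

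Less is known about other ellipses. For $\alpha=0$, theorems of Nowak~\cite{Nowak} and Krupi\v cka on convex domains give $\Omega_-\big(t^{1/2}(\log t)^{1/4}\big)$ and $\Omega_+(t^{1/2})$, respectively (see~\cite[Section 3.1]{IKKN}). For general $\alpha$, the limiting distribution of $P(t)/\sqrt t$ was investigated in~\cite{BCDL} and~\cite{Bleher}, but a limiting distribution does not say how soon a large value occurs.

Our main theorem, proved in Section~\ref{Riesz section}, gains a power of the logarithm in all cases and with both signs.

\begin{theorem}\label{main theorem}
For every ellipse $\E$ and every $\alpha\in\R^2$,
\[
P(t)=\Omega_\pm\big(t^{1/2}(\log t)^{1/4000}\big).
\]
\end{theorem}

The exponent has not been optimized. It falls well short of Hardy's $\frac14$, which our argument does not reach.

Counting the eigenvalues of a flat torus amounts to counting lattice points in an ellipse, and so we have the following immediate consequence.

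\begin{cor}
On every flat two-dimensional torus, of area $A$ say, the number of Laplace eigenvalues not exceeding $\mu$ is $A\mu/4\pi+\Omega_\pm\big(\mu^{1/4}(\log\mu)^{1/4000}\big)$.
\end{cor}

The function $P(t)/\sqrt t$ behaves like a trigonometric series whose frequencies are the square roots of the values of a quadratic form. To steer the terms of this series we need lower bounds for integer combinations of the frequencies, and here there are two obstacles. First, even for the square roots of $k$ integers, the known explicit bounds are doubly exponential in $k$ (see~\cite{BFMS} and~\cite{AFIT}). Second, the coefficients of the form may be transcendental, and then there is no algebraic norm from which to obtain a bound at all. Our second theorem, proved in Section~\ref{conclusion section}, overcomes both obstacles for a large subset of the frequencies.

\begin{theorem}\label{separation theorem}
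For every $\E$ and $\alpha$, there are arbitrarily large $R$ for which some $R$-separated set consists of at least $R^{1.9}$ vectors, all of them $R$-visible.
\end{theorem}

We now explain the terminology.

\begin{definition}
Write $\E$ as the image of the unit disk under a matrix $A$, and set $\lambda(\n)=|A^{\mathsf T}\n|$. Rescaling $\E$ merely rescales $t$, so we assume throughout that $\lambda(1,0)=1$. Then for $\n=(m,n)$ we have
\[
\lambda(\n)^2=\ell_\n(\theta),\qquad\text{where }\ \ell_\n(z)=m^2+mnz_1+n^2z_2
\]
and where $\theta=(\theta_1,\theta_2)\in\R^2$ satisfies $\theta_1^2<4\theta_2$. Given a large real number $R$, put $\eta=\exp(-R^{1000})$. A finite set $\D\subset\Z^2$ is \emph{$R$-separated} if
\[
\Big|\sum_{\n\in\D}\ep_\n\lambda(\n)\Big|\ge\eta
\]
whenever the coefficients $\ep_\n\in\{0,\pm1,\pm2\}$ are not all zero.
\qedef
\end{definition}

\begin{definition}\label{visible def}
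For $\n\in\Z^2$ with $0<\lambda(\n)\le R$, let $\mathcal C(\n)$ be the set of $\n'\in\Z^2$ with $|\lambda(\n')-\lambda(\n)|<\eta$. We call $\n$ \emph{$R$-visible} if
\[
\Big|\sum_{\n'\in\mathcal C(\n)}w(\lambda(\n'))\cos(2\pi\alpha\cdot\n')\Big|\ge R^{-0.01}\,w(\lambda(\n))
\]
for every nonnegative function $w$. This condition, which is automatic when $\alpha=0$, says that the term belonging to $\n$ is not cancelled by terms of nearly the same frequency. Finally, we call $R$ \emph{deficient} if every $R$-separated set of $R$-visible vectors has fewer than $R^{1.9}$ elements.
\qedef
\end{definition}

Several classical devices enter the proofs. Nonnegative trigonometric products were applied to the circle problem in~\cite{Ingham} and~\cite{Gang}, and the use of a small parameter to suppress their higher-order terms is familiar from the theory of Sidon sets~\cite{Drury}. Multiplying over all changes of sign of the square roots is the basis of~\cite{BFMS}. We apply that operation to an interpolation determinant in the style of Laurent~\cite{Laurent}, whose nonvanishing comes from the zero estimate of Masser~\cite{Masser} and Philippon~\cite{Philippon}. Masser~\cite{Masser2} had earlier used zero estimates to control linear relations under specialization. Our treatment of transcendental $\theta$ is modelled on Gel'fond's transcendence criterion~\cite{Gelfond} and its versions with multiplicities due to Laurent and Roy~\cite{LR}.

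In Section~\ref{large values section} we deduce Theorem~\ref{main theorem} from Theorem~\ref{separation theorem}. In Section~\ref{visible section} we find visible vectors $\n$ for which the $\ell_\n$ lie in many different square classes. Section~\ref{determinant section} shows that a deficient value of $R$ gives rise to an integer polynomial that is extremely small near $\theta$. In Section~\ref{elimination section} we show that such polynomials cannot exist for all large $R$.

Implied constants may depend on $\E$ and $\alpha$, as may the meaning of ``large''. We write $e(x)=e^{2\pi ix}$, and we measure distances in $\C^2$ by the maximum norm.

\section{Large values of the error term}\label{large values section}

The aim of this section is to reduce Theorem~\ref{main theorem} to Theorem~\ref{separation theorem}. Section~\ref{smoothing section} expresses a local average of $P(t)/\sqrt t$ as an absolutely convergent series, and Section~\ref{Riesz section} tests this series against a Riesz product.

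\subsection{A smoothed expansion}\label{smoothing section}

\begin{definition}
Fix a smooth even function $\kappa\ge0$, supported in $[-1,1]$ and of integral $1$, whose Fourier transform $\hat\kappa$ is nonnegative everywhere and at least $\frac12$ on $[-1,1]$. (The convolution of a narrow even bump with itself will do.) Define
\[
a_R(\n)=\frac{\hat\kappa(\lambda(\n)/R)\cos(2\pi\alpha\cdot\n)}{\lambda(\n)^{3/2}}
\quad\text{and}\quad
F_R(t)=\sum_{\n\ne0}a_R(\n)\cos\big(2\pi\lambda(\n)t-\tfrac{3\pi}4\big).
\]
Note that $\sum_\n|a_R(\n)|\ll R^{1/2}$, and that the vectors with $\lambda(\n)>R^2$ contribute $O(1)$ to this sum.
\qedef
\end{definition}

\begin{lemma}\label{smoothing lemma}
For $R\ge1$ and $t\ge2$,
\[
\int\frac{P(t+u/R)}{\sqrt{t+u/R}}\,\kappa(u)\,du=\frac{|\E|}{\pi^2}F_R(t)+O\Big(\frac1t\Big).
\]
\end{lemma}

\begin{proof}
Let $g_t$ be $t^{-1/2}$ times the indicator function of $\alpha+t\E$. At $\n\ne0$, with $\lambda=\lambda(\n)$, its Fourier transform is $e(-\alpha\cdot\n)$ times
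\[
\frac{|\E|}\pi\,\frac{t^{1/2}J_1(2\pi\lambda t)}{\lambda}
=\frac{|\E|}{\pi^2}\,\frac{\cos(2\pi\lambda t-\frac{3\pi}4)}{\lambda^{3/2}}+O\Big(\frac1{t\lambda^{5/2}}\Big).
\]
The function $\int g_{t+u/R}\,\kappa(u)\,du$ is smooth and compactly supported. The lemma follows on applying Poisson summation to it and pairing $\n$ with $-\n$.
\end{proof}

\subsection{A Riesz product}\label{Riesz section}

\begin{proof}[Proof of Theorem~\ref{main theorem}, assuming Theorem~\ref{separation theorem}]
Let $R$ be large, and let $\D$ be an $R$-separated set of at least $R^{1.9}$ vectors, all $R$-visible. Put $T=\eta^{-2}$ and $\langle f\rangle=\int f(Tu)\kappa(u)\,du$. Thus $\langle e(\mu t)\rangle=\hat\kappa(T\mu)$, which is $O(\eta^2)$ when $|\mu|\ge\eta$. For $\n\in\D$ set
\[
A(\n)=\sum_{\n'\ne0}a_R(\n')\,\hat\kappa\big(T(\lambda(\n')-\lambda(\n))\big).
\]
The terms with $\n'\notin\mathcal C(\n)$ contribute $O(\eta)$, so visibility gives $|A(\n)|\gg R^{-1.51}$.

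Fix a sign $\pm$. For $0<\beta<1$, consider the nonnegative function
\[
\Pi(t)=\prod_{\n\in\D}\Big(1\pm\beta\,\sgn A(\n)\cos\big(2\pi\lambda(\n)t-\tfrac{3\pi}4\big)\Big).
\]
Expand $\Pi$ into exponentials $e(\mu t)$. Because $\D$ is $R$-separated, the frequencies $\mu$ are spaced at least $\eta$ apart. It follows that $\langle\Pi\rangle=1+O(\eta)$, and that $\sum_\mu\hat\kappa(T(\mu-x))\ll1$ uniformly in $x$. Every exponential that involves two or more elements of $\D$ has a coefficient of modulus at most $\beta^2$. Therefore
\[
\pm\langle F_R\Pi\rangle=\frac\beta2\sum_{\n\in\D}|A(\n)|+O\big(\beta^2R^{1/2}+1\big).
\]
The sum is $\gg R^{0.39}$. Taking $\beta$ to be a small constant times $R^{-0.11}$, we find a point $t_1\in[-T,T]$ with $\pm F_R(t_1)\gg R^{0.28}$.

There are $O(R^4)$ vectors with $\lambda(\n)\le R^2$. By Dirichlet's theorem, there is a positive integer $q\le\exp(R^5)$ such that $2qT\lambda(\n)$ is within $1/R$ of an integer for all of them. The point $t_2=t_1+2qT$ then satisfies $F_R(t_2)=F_R(t_1)+O(1)$ and $\log t_2\asymp R^{1000}$. By Lemma~\ref{smoothing lemma}, some $t$ within distance $1$ of $t_2$ has
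\[
\pm P(t)/\sqrt t\gg R^{0.28}\gg(\log t)^{1/4000}.
\]
Since $R$ can be taken arbitrarily large, the theorem follows.
\end{proof}

\section{Visible vectors and square classes}\label{visible section}

By a \emph{square class} of a field $\F$ we mean an element of $\F^\times/(\F^\times)^2$. In Section~\ref{multiples section} we show that every short vector has a visible multiple, unless $\theta$ is extremely close to a rational point. Passing to a multiple of $\n$ does not change the square class of $\ell_\n$, and in Section~\ref{classes section} we count these classes in the fields that we will meet. Rational $\theta$ requires a separate argument, given in Section~\ref{rational section}.

\subsection{Visible multiples}\label{multiples section}

\begin{lemma}\label{multiples lemma}
For every large $R$, at least one of the following holds:
\begin{enumerate}
\item there are integers $b_0,b_1,b_2\ll R^4$, with $b_0\ne0$, such that $b_0\theta_i-b_i\ll R^3\eta$ for $i=1,2$;
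\item every $\n\in\Z^2$ with $0<\lambda(\n)\le R/36$ has an $R$-visible integer multiple.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W(x_1,x_2)=(x_1^2,x_1x_2,x_2^2)$ and $\Theta=(1,\theta_1,\theta_2)$, so that $\lambda^2=\Theta\cdot W$. Consider all differences $u=W(\n')-W(\n)$ with $0<\lambda(\n)\le R$ and $\n'\in\mathcal C(\n)$. These are integer vectors satisfying $|u|\ll R^2$ and $\Theta\cdot u\ll R\eta$.

Suppose that two of them, $u$ and $u'$, are linearly independent. Then $b=(b_0,b_1,b_2)=u\times u'$ is nonzero, and
\[
\Theta\times b=(\Theta\cdot u')u-(\Theta\cdot u)u'\ll R^3\eta .
\]
This gives the inequalities in (a). They in turn force $b_0\ne0$, since otherwise $b$ would vanish.

Otherwise all the differences are multiples of a single one, $u$. The real points of the cone $u_1u_3=u_2^2$ have the form $\pm W(\mathbf x)$, and at such points $|\Theta\cdot u|\gg|u|$. So our $u$ is either zero or off the cone. In either case $W(\n)+\R u$ meets the cone in at most two points. Hence for each $\n$ there is $\n^*\in\R^2$ such that $W(\mathbf x)\in W(\n)+\R u$ implies $\mathbf x\in\{\pm\n,\pm\n^*\}$.

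If $\lambda(\n)\le R/36$ and $1\le q\le36$, homogeneity now gives $\mathcal C(q\n)\subset\{\pm q\n,\pm q\n^*\}$. By Dirichlet's theorem we can choose $q\le36$ so that $q\alpha\cdot\n$ and $q\alpha\cdot\n^*$ are both within $\frac16$ of an integer. All the cosines in Definition~\ref{visible def} are then at least $\frac12$, and so $q\n$ is $R$-visible.
\end{proof}

\subsection{Counting square classes}\label{classes section}

Call $\n=(m,n)$ \emph{reduced} if $m$ and $n$ are coprime and $n>0$. Distinct reduced vectors give nonproportional linear polynomials $\ell_\n$, which lie in distinct square classes of $\Q(z_1,z_2)$. Most of this distinctness survives restriction to a curve.

\begin{lemma}\label{curve lemma}
Let $G\in\Z[z_1,z_2]$ be irreducible of degree $\delta\ge1$, with $G\ne\pm(z_1^2-4z_2)$, and let $\F$ be the fraction field of $\Q[z_1,z_2]/(G)$. For all but $O(\delta^2)$ reduced vectors $\n$, the image of $\ell_\n$ in $\F$ is nonzero and shares its square class with at most one other $\ell_{\n'}$ with $\n'$ reduced.
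\end{lemma}

\begin{proof}
The polynomial $G^*(x,y)=G(-x-y,xy)$ is nonconstant and symmetric, so it has positive degree in $y$. Now $G$ is squarefree over $\C$, and the substitution is a local isomorphism away from $x=y$. Hence the only possible repeated factor of $G^*$ is $x-y$. That factor does not occur, because $G$ does not vanish on the parabola $z_1^2=4z_2$. Therefore $\Res_y(G^*,\partial G^*/\partial y)$ is a nonzero polynomial in $x$ of degree $O(\delta^2)$.

If $x=m/n$ is not one of its roots, then $G^*(x,\cdot)$ has a simple zero $y$. Since $y\mapsto(-x-y,xy)$ parametrizes the line $\ell_\n=0$, this line meets the curve $G=0$ transversally at a smooth point. The order of vanishing at that point is an integer-valued valuation on $\F$. It takes the value $1$ on $\ell_\n$, and the value $0$ on $\ell_{(m',n')}$ unless $m'/n'\in\{x,y\}$.
\end{proof}

\begin{lemma}\label{number field lemma}
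Suppose that $\theta_1$ and $\theta_2$ are algebraic. For large $R$, the numbers $\ell_\n(\theta)$ with $0<\lambda(\n)\le R$ represent $\gg R^{1.95}/\log R$ square classes of $\Q(\theta_1,\theta_2)$.
\end{lemma}

\begin{proof}
Write $\ell_\n(\theta)=(m-\tau n)(m-\bar\tau n)$, where $\tau$ is algebraic and not real. There are $\gg R^{1.95}/\log R$ primes $p\in(R^{1.95},2R^{1.95}]$ that split completely in $\Q(\tau,\bar\tau)$. Fix a prime $\mathfrak p$ above each. As $R$ is large, $\tau$ and $\bar\tau$ are $\mathfrak p$-integral and distinct modulo $\mathfrak p$. Each of our numbers $\ell_\n(\theta)$ is nonzero, with bounded denominator and with norm at most $R^{O(1)}$ in absolute value. It is therefore divisible by only $O(1)$ of the primes $\mathfrak p$.

The congruence $m\equiv\tau n\pmod{\mathfrak p}$ defines a sublattice of $\Z^2$ of index $p$. Discard the $O(R^{1.94})$ primes for which this lattice has a nonzero vector of length at most $R^{0.97}$. For each remaining prime, the lattice has a basis of two vectors of length $O(R^{0.98})$. The same congruence modulo $\mathfrak p^2$ defines a lattice of index $p^2$, so for one of the two basis vectors $\n$ the number $m-\tau n$ is divisible by $\mathfrak p$ exactly once. This $\n$ is too short to be divisible by $p$, whence $m-\bar\tau n\equiv(\tau-\bar\tau)n\not\equiv0\pmod{\mathfrak p}$.

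Thus $\ell_\n(\theta)$ has valuation $1$ at $\mathfrak p$, and every element of its square class has odd valuation there. A given class can therefore arise from only $O(1)$ of the remaining primes.
\end{proof}

\subsection{Rational ellipses}\label{rational section}

\begin{lemma}\label{rational lemma}
Suppose that $\theta\in\Q^2$. There are arbitrarily large $R$ for which the numbers $\ell_\n(\theta)$, with $\n$ ranging over the $R$-visible vectors, represent at least $R^{1.94}$ square classes of~$\Q$.
\end{lemma}

\begin{proof}
Let $b$ be a common denominator of $\theta_1$ and $\theta_2$, and put
\[
r(\nu)=\sum_{b\lambda(\n)^2=\nu}\cos(2\pi\alpha\cdot\n)\ll_\ep\nu^\ep .
\]
For large $R$, all vectors in $\mathcal C(\n)$ have the same value of $\lambda$. So a vector $\n$ with $0<\lambda(\n)\le R$ is $R$-visible precisely when $|r(b\lambda(\n)^2)|\ge R^{-0.01}$.

Suppose that the lemma is false. Any $J$ square classes contain $O(R\sqrt J)$ positive integers up to $bR^2$. Hence only $O(R^{1.97})$ of these integers have $|r(\nu)|\ge R^{-0.01}$, and it follows that
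\begin{equation}\label{small variance}
\sum_{\nu\le X}r(\nu)^2\ll X^{0.99}\qquad(X\ge1).
\end{equation}
Now let $T$ be large, and take $R=T\log T$ and $h=1/(8|\E|T)$. The difference $F_R(t+h)-F_R(t)$ is the real part of a series $\sum_\nu c_\nu e(t\sqrt{\nu/b})$ with
\[
c_\nu\ll h\,\nu^{-1/4}|r(\nu)|\,\hat\kappa\big(\sqrt{\nu/b}/R\big).
\]
The $\nu$th frequency lies at distance $\gg\nu^{-1/2}$ from the others. The mean value theorem of Montgomery and Vaughan~\cite{MV}, together with~\eqref{small variance}, thus gives
\begin{equation}\label{mean square}
\int_T^{2T}|F_R(t+h)-F_R(t)|^2\,dt\ll\sum_\nu|c_\nu|^2(T+\nu^{1/2})\ll h^2R^{1.98}=o(1).
\end{equation}

On the other hand, $P(t)\ll t$, and $P$ has $O(T^2)$ jumps in $[T-1,2T+1]$. Between the jumps, the derivative of $P(t)/\sqrt t$ is $O(T^{1/2})$. For all $t\in[T,2T]$ outside a set of measure $o(T)$, neither $t$ nor $t+h$ is within $1/R$ of a jump. For such $t$, Lemma~\ref{smoothing lemma} yields
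\[
\frac{|\E|}{\pi^2}\big(F_R(t+h)-F_R(t)\big)=\frac{P(t+h)-P(t)}{\sqrt t}+o(T^{-1/2}).
\]
The numerator differs from an integer by $t/4T+o(1)$, and $\frac14\le t/4T\le\frac12$. So the integral in~\eqref{mean square} is $\gg1$, which is a contradiction.
\end{proof}

\section{An interpolation determinant}\label{determinant section}

In this section we turn a large supply of approximate relations among the frequencies into a single polynomial that is very small near $\theta$. Section~\ref{zero section} records the notion of smallness and the zero estimate that we need, and Section~\ref{construction section} carries out the construction.

\subsection{Flat polynomials and a zero estimate}\label{zero section}

\begin{definition}
For a nonzero polynomial $\Delta$ with integer coefficients, let $\|\Delta\|$ be the sum of the absolute values of the coefficients, and set $\size\Delta=1+\deg\Delta+\log\|\Delta\|$. The size of an algebraic number is the size of its minimal polynomial over $\Z$. For $s,H\ge1$, we say that $\Delta$ is \emph{$(s,H)$-flat} at a point $\xi$ if there is a positive integer $n$ such that $\size\Delta\le sn$ and
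\[
|\Delta(z)|\le e^{-Hn}\quad\text{for all complex $z$ with }|z-\xi|\le e^{-H}.
\]
The integer $n$ will be exponentially large in our applications, but only $s$ and $H$ will matter.
\qedef
\end{definition}

The next lemma is the case of the additive group in the zero estimate of Masser and Philippon; see~\cite[Theorem 5.1]{Wald}.

\begin{lemma}\label{zero estimate}
Let $K$ be an algebraically closed field of characteristic zero, and let $\Sigma$ be a finite subset of $K^r$ containing $0$. Suppose that a nonzero polynomial of total degree at most $d$ vanishes at every sum of $r$ elements of $\Sigma$. Then there is a vector subspace $U\ne K^r$ such that $\Sigma$ meets at most $d^{\codim U}$ cosets of $U$.
\end{lemma}

\subsection{The construction}\label{construction section}

\begin{prop}\label{determinant prop}
Let $\mathfrak P$ be a prime ideal of $\Q[z_1,z_2]$, and let $\F$ be the fraction field of the quotient ring. Let $R$ be deficient and large, independently of $\mathfrak P$. Suppose that there are $k=\lceil R^{1.92}\rceil$ vectors $\n_j$, all $R$-visible, such that the $\ell_{\n_j}$ are nonzero in $\F$ and lie in distinct square classes. Then there is a polynomial $\Delta\in\Z[z_1,z_2]$, not in $\mathfrak P$, that is $(R^{14},H)$-flat at $\theta$ for every $H$ with $R^{15}\le H\le R^{1000}$.
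\end{prop}

\begin{proof}
Write $\ell_j=\ell_{\n_j}$ and $\lambda_j=\lambda(\n_j)$. Choose a maximal $R$-separated subset of $\{\n_1,\dots,\n_k\}$. It has $r_0<R^{1.9}<k/2$ elements; let $\xi\in\R^{r_0}$ list their frequencies. By maximality, there are vectors $v_j\in\Z^{r_0}$, with entries at most $4$ in absolute value, such that
\begin{equation}\label{relations}
|2\lambda_j-v_j\cdot\xi|\le2\eta\qquad(1\le j\le k).
\end{equation}
In particular, no $v_j$ is zero.

\medskip\noindent\emph{Step 1: passing to a subset.}
Choose square roots $\omega_j$ of the $\ell_j$ in an algebraic closure $K$ of $\F$. For $c\in\Q^k$ put
\[
y(c)=\sum_j c_jv_j/\omega_j .
\]
For a subspace $E\subset\Q^k$ define $f(E)=\dim E-2\rho(E)$, where $\rho(E)$ is the dimension of the $K$-span of $y(E)$. We have $f(E+E')+f(E\cap E')\ge f(E)+f(E')$. Hence a sum of two subspaces that maximize $f$ also maximizes $f$, and there is a largest maximizer $E_0$.

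An automorphism $\sigma$ of $K/\F$ satisfies $\sigma y(c)=y(D_\sigma c)$, where $D_\sigma$ is the diagonal matrix with entries $\sigma\omega_j/\omega_j=\pm1$. Thus $f(D_\sigma E)=f(E)$, and so $D_\sigma E_0=E_0$. Since the square classes are distinct, so are the characters $\sigma\mapsto\sigma\omega_j/\omega_j$, and the $D_\sigma$ therefore span all diagonal matrices. It follows that $E_0=\Q^J$ for some set of indices $J$. This set is nonempty, because $f(E_0)\ge k-2r_0>0$.

From now on we keep only the indices in $J$. The remaining $v_j$ span a space of some dimension $r$, with $1\le r<k/2$. We project them onto $r$ coordinates chosen so that the projection is injective on this space. By Cramer's rule, \eqref{relations} continues to hold for $j\in J$ with a new vector $\xi\in\R^r$ satisfying $|\xi|\le e^{O(k\log k)}$. We may suppose that $\xi_1$ is its largest coordinate in absolute value, and then $|\xi_1|\gg1/k$.

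The projection does not change $f$ on subspaces of $\Q^J$. If $U$ is a subspace of $K^r$ and $E=\{c\in\Q^J\colon y(c)\in U\}$, then $\dim E-2\dim U\le f(E)\le\#J-2r$. In other words,
\begin{equation}\label{codimension}
\codim E\ge2\codim U .
\end{equation}

\medskip\noindent\emph{Step 2: the polynomial.}
Set
\[
\B=\{c\in\Z^J\colon|c_j|\le k^4\},\qquad V=2k^5+1,\qquad d=kV,\qquad N=\binom{d+r}r,
\]
and let $\Sigma=\{y(c)\colon c\in\Z^J,\ |c_j|\le k^3\}$. By~\eqref{codimension}, for every subspace $U\ne K^r$ the set $\Sigma$ meets at least $(2k^3+1)^{2\codim U}>d^{\codim U}$ cosets of $U$. Sums of $r$ elements of $\Sigma$ lie in $y(\B)$. By Lemma~\ref{zero estimate}, no nonzero polynomial of degree at most $d$ vanishes on $y(\B)$.

Introduce variables $X=(X_j)_{j\in J}$, and put $\Omega=\prod_jX_j$ and
\[
Y(c)=\Omega\sum_jc_jv_j/X_j\in\Z[X]^r .
\]
Let $M(X)$ be the $\#\B\times N$ matrix whose row indexed by $c$ lists the values at $Y(c)$ of all monomials of degree at most $d$. We have just shown that $M(\omega)$ has rank $N$. For $\ep\in\{\pm1\}^J$, the symmetry of $\B$ shows that $M(\ep X)$ is obtained from $M(X)$ by permuting rows.

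For an $N\times\#\B$ matrix $B$, consider
\[
\Phi(X)=\prod_{\ep\in\{\pm1\}^J}\det\big(BM(\ep X)\big).
\]
The value $\Phi(\omega)$ is a nonzero polynomial in the entries of $B$, of degree at most $2^k$ in each. We may therefore fix $B$, with integer entries in $[0,2^k]$, so that $\Phi(\omega)\ne0$. The polynomial $\Phi$ is even in each $X_j$. Substituting $\ell_j(z)$ for $X_j^2$ produces a polynomial $\Delta_0\in\Z[z_1,z_2]$ that is not in $\mathfrak P$.

Put $n=2^{\#J}N$ and $L=k^7\log k$, noting that $L\ll R^{13.5}$. The entries of $BM(\ep X)$ have degree at most $kd$ and satisfy $\|\cdot\|\le e^{O(d\log k)}$. Also $\log N\ll k\log k$ and $\|\ell_j\|\ll R^2$. Consequently
\begin{equation}\label{size bound}
\size\Delta_0\ll Ln .
\end{equation}

\medskip\noindent\emph{Step 3: the upper bound.}
Let $|z-\theta|\le e^{-H}$, and give $X_j$ the value of the square root of $\ell_j(z)$ that is close to $\lambda_j$. Since $\eta\le e^{-H}$, the relations~\eqref{relations} give
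\[
\frac{\xi\cdot Y(c)}{2\Omega}=\sum_jc_j\frac{v_j\cdot\xi}{2X_j}=\sum_jc_j+O\big(k^5R^2e^{-H}\big)\qquad(c\in\B).
\]
The sum $\sum_jc_j$ is an integer of absolute value at most $k^5$, so the points $Y(c)$ lie very close to $V$ parallel hyperplanes. Accordingly, the polynomial
\[
\Psi(Y)=\prod_{|\nu|\le k^5}\frac{\xi\cdot Y-2\nu\Omega}{\xi_1}
\]
satisfies $|\Psi(Y(c))|\le e^{O(L)-H}$ for all $c\in\B$. It has total degree $V$ and is monic of degree $V$ in $Y_1$.

In the list of monomials indexing the columns of $M$, replace each monomial of the form $Y_1^VY^{\mathbf a}$ by $\Psi(Y)Y^{\mathbf a}$. When the monomials are ordered by their degree in $Y_1$, this change of basis is unitriangular, so it does not affect the determinants. The number of columns replaced is
\[
\binom{d-V+r}r\ge\Big(1-\frac1k\Big)^rN\ge\frac N2 .
\]
In these columns the entries of $BM(\ep X)$ are now at most $e^{O(L)-H}$ in modulus, while in the others they are at most $e^{O(L)}$. Hence
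\[
|\Delta_0(z)|=|\Phi(X)|\le e^{O(Ln)-Hn/2}\le e^{-Hn/3},
\]
because $H\ge R^{15}$. In view of~\eqref{size bound}, the polynomial $\Delta=\Delta_0^3$ has the required properties.
\end{proof}

\section{Elimination of the parameters}\label{elimination section}

If $\theta$ is algebraic, Liouville's inequality forces a sufficiently flat polynomial to vanish at $\theta$. The task of this section is to reduce to that case. In Section~\ref{resultant section} we use resultants to extract algebraic approximations of small size from flat polynomials. In Section~\ref{conclusion section} we compare the approximations obtained at consecutive scales.

\subsection{Two lemmas on resultants}\label{resultant section}

We recall some standard facts about the Mahler measure $\mathcal M$ (see~\cite[Chapter 3]{Wald}). It is multiplicative, and it is at least $1$ on nonzero integer polynomials. In at most two variables, $\mathcal M(G)\le\|G\|\le4^{\deg G}\mathcal M(G)$. For a polynomial in one variable with leading coefficient $a$ and roots $\beta$, it equals $|a|\prod\max(1,|\beta|)$.

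All resultants below are taken with respect to $z_2$. The Sylvester determinant shows that $\size\Res(G,G')\ll\size G\cdot\size G'$ whenever the resultant is nonzero.

\begin{lemma}\label{first elimination}
Let $\Delta\in\Z[z_1,z_2]$ be $(s,H)$-flat at $\theta$, where $H/s^3$ is large. Then at least one of the following holds:
\begin{enumerate}
\item $\Delta$ has an irreducible factor $G$, of positive degree in $z_2$ and with $\size G\ll s$, that has a zero within $e^{-H/4s}$ of $\theta$;
\item some polynomial in $\Z[z_1]$ is $(O(s^3),H)$-flat at $\theta_1$.
\end{enumerate}
If $\Delta$ does not involve $z_1$, then \textup{(a)} holds.
\end{lemma}

\begin{proof}
Let $n$ be as in the definition of flatness, and let $a(z_1)$ be the leading coefficient of $\Delta$ as a polynomial in $z_2$. Let $G_j$ be the distinct irreducible factors of $\Delta$ that involve $z_2$, and let $m_j$ be their multiplicities. The facts recalled above give
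\begin{equation}\label{factor sizes}
\sum_jm_j\size G_j\ll sn .
\end{equation}
Put $S_{ij}=\Res(G_i,G_j)$ for $i\ne j$ and $S_{jj}=\Res(G_j,\partial G_j/\partial z_2)$. Then
\[
S=a^n\prod_{i,j}S_{ij}^{m_im_j}
\]
is a nonzero element of $\Z[z_1]$ of size $O(s^2n^2)$. Assuming that (a) fails, we show that
\begin{equation}\label{S small}
|S(z_1)|\le e^{-Hn^2/64s}\qquad\text{whenever }|z_1-\theta_1|\le e^{-H}.
\end{equation}
This will prove the lemma. Indeed $S^{\lceil64s\rceil}$ is then as required in (b); and if $\Delta$ does not involve $z_1$, then $S$ is a nonzero integer, so that~\eqref{S small} is impossible.

If $|a(z_1)|\le e^{-Hn/4}$, then $|S(z_1)|\le\exp(O(s^2n^2)-Hn^2/4)$, which is enough. Otherwise, list the roots $\beta$ of all the polynomials $G_j(z_1,\cdot)$, with repetition, and give each root of $G_j(z_1,\cdot)$ the weight $m(\beta)=m_j$. The total weight is at most $sn$. Averaging $\log|\Delta(z_1,z_2)|$ over the circle $|z_2-\theta_2|=e^{-H}$ gives
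\[
\sum_\beta m(\beta)\log\max\big(e^{-H},|\beta-\theta_2|\big)\le-\tfrac34Hn .
\]
Call a root \emph{near} if $|\beta-\theta_2|\le e^{-H/4s}$. The other roots contribute at least $-Hn/4$ to the sum, so the near roots have total weight $m\ge n/2$.

Each near root has weight less than $n/4$, since otherwise~\eqref{factor sizes} would give (a). The sum of $m(\beta)m(\beta')$ over ordered pairs of different near entries of the list is therefore at least $m^2-mn/4\ge n^2/8$.

Now write each $S_{ij}(z_1)$ in terms of leading coefficients and differences of roots. Bound $|\beta-\beta'|$ by $2e^{-H/4s}$ when both roots are near, and by $2\max(1,|\beta|)\max(1,|\beta'|)$ otherwise. Since $\mathcal M(G_j(z_1,\cdot))\le e^{O(\size G_j)}$, we obtain
\[
|S(z_1)|\le\exp\Big(O(s^2n^2)-\frac H{4s}\cdot\frac{n^2}8\Big).
\]
As $H/s^3$ is large, this proves~\eqref{S small}.
\end{proof}

\begin{lemma}\label{second elimination}
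Let $G\in\Z[z_1,z_2]$ be irreducible and of positive degree in $z_2$, with $\size G\le s$, and suppose that $G$ has a zero within $e^{-4sH}$ of $\theta$. Let $\Delta$ be $(s',H)$-flat at $\theta$ and not divisible by $G$. If $H/ss'$ is large, then some polynomial in $\Z[z_1]$ is $(O(s^2s'),4sH)$-flat at $\theta_1$.
\end{lemma}

\begin{proof}
Let $n$ be the integer attached to $\Delta$, and let $a(z_1)$ be the leading coefficient of $G$ in $z_2$. The polynomial $S=a^n\Res(G,\Delta)$ is nonzero and has size $O(ss'n)$. Let $|z_1-\theta_1|\le e^{-4sH}$. We claim that
\[
|S(z_1)|\le e^{O(ss'n)-Hn}\le e^{-Hn/2}.
\]
This is clear if $|a(z_1)|\le e^{-H}$. Otherwise, note that $|G(z_1,\theta_2)|\le e^{O(s)-4sH}\le e^{-2sH}$. The polynomial $G(z_1,\cdot)$ has at most $s$ roots $\beta$, so one of them lies within $e^{-H}$ of $\theta_2$. If $d$ is the degree of $\Delta$ in $z_2$, then
\[
\Res(G,\Delta)(z_1)=a(z_1)^d\prod_\beta\Delta(z_1,\beta).
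\]
One factor in the product has modulus at most $e^{-Hn}$, and each of the others has modulus at most $e^{O(s'n)}\max(1,|\beta|)^d$. The claim follows, since $\mathcal M(G(z_1,\cdot))\le e^{O(s)}$. The required polynomial is $S^{\lceil8s\rceil}$.
\end{proof}

Neither proof used any special property of $\theta$, so both lemmas remain true with the two variables exchanged. In particular, the last sentence of Lemma~\ref{first elimination} gives the following.

\begin{cor}\label{one variable}
Let $i\in\{1,2\}$. If an integer polynomial in one variable is $(s,H)$-flat at $\theta_i$ and $H/s^3$ is large, then there is an algebraic number of size $O(s)$ within $e^{-H/4s}$ of $\theta_i$.
\end{cor}

\subsection{Comparing scales}\label{conclusion section}

\begin{prop}\label{algebraic prop}
If every large $R$ is deficient, then $\theta_1$ and $\theta_2$ are algebraic.
\end{prop}

\begin{proof}
We show that for every large integer $R$ there is an algebraic number $\beta_R$ with
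\begin{equation}\label{approximant}
\size\beta_R\le R^{240}\qquad\text{and}\qquad|\beta_R-\theta_1|\le\exp(-R^{700}).
\end{equation}
If Lemma~\ref{multiples lemma}(a) holds for $R$ or for $R^{15}$, we take $\beta_R=b_1/b_0$. So assume that Lemma~\ref{multiples lemma}(b) holds for both.

There are $\gg R^2$ reduced vectors with $\lambda(\n)\le R/36$, and their visible multiples give distinct square classes of $\Q(z_1,z_2)$. Proposition~\ref{determinant prop}, with $\mathfrak P=0$, provides a polynomial that is $(R^{14},R^{1000})$-flat at $\theta$. We apply Lemma~\ref{first elimination} to it. In case (b) we obtain a polynomial that is $(O(R^{42}),R^{1000})$-flat at $\theta_1$, and Corollary~\ref{one variable} gives~\eqref{approximant}.

In case (a) we obtain an irreducible polynomial $G$, of size at most some $s\asymp R^{14}$, with a zero within $\exp(-R^{986}/4)$ of $\theta$. It is not $\pm(z_1^2-4z_2)$, because $\theta_1^2\ne4\theta_2$. There are $\gg R^{30}$ reduced vectors with $\lambda(\n)\le R^{15}/36$, and Lemma~\ref{curve lemma} excludes only $O(R^{28})$ of them. Hence the $R^{15}$-visible vectors give $\gg R^{30}$ square classes in the fraction field of $\Q[z_1,z_2]/(G)$.

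We may therefore apply Proposition~\ref{determinant prop} again, with $R^{15}$ in place of $R$ and with $\mathfrak P=(G)$. It provides a polynomial, not divisible by $G$, that is $(R^{210},R^{970})$-flat at $\theta$. By Lemma~\ref{second elimination}, some polynomial in $\Z[z_1]$ is $(O(R^{238}),H)$-flat at $\theta_1$ with $H\asymp R^{984}$. Once more Corollary~\ref{one variable} gives~\eqref{approximant}.

By Liouville's inequality, distinct algebraic numbers of size $O(R^{240})$ differ by at least $\exp(-O(R^{480}))$. So~\eqref{approximant} forces $\beta_R=\beta_{R+1}$ for all large $R$. The sequence $\beta_R$ is thus eventually constant, and its limit $\theta_1$ is algebraic. Using the lemmas of Section~\ref{resultant section} with the variables exchanged, we find in the same way that $\theta_2$ is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{separation theorem}]
Suppose, to the contrary, that every large $R$ is deficient. By Proposition~\ref{algebraic prop}, $\F=\Q(\theta_1,\theta_2)$ is a number field. We claim that for arbitrarily large $R$, the numbers $\ell_\n(\theta)$ with $\n$ an $R$-visible vector represent at least $R^{1.94}$ square classes of $\F$. If $\theta\in\Q^2$, this is Lemma~\ref{rational lemma}. If not, Liouville's inequality rules out Lemma~\ref{multiples lemma}(a) for large $R$, and the claim follows from Lemma~\ref{multiples lemma}(b) and Lemma~\ref{number field lemma}, the latter applied with $R/36$.

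For such an $R$, apply Proposition~\ref{determinant prop} with $\mathfrak P$ the ideal of polynomials that vanish at $\theta$. We obtain a polynomial $\Delta\in\Z[z_1,z_2]$ and a positive integer $n$ with
\[
\size\Delta\le R^{14}n\qquad\text{and}\qquad0<|\Delta(\theta)|\le\exp(-R^{1000}n).
\]
But clearing denominators and taking the norm from the fixed field $\F$ shows that $|\Delta(\theta)|\ge\exp(-O(\size\Delta))$. When $R$ is large, this is a contradiction.
\end{proof}

\end{document}
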